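\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\LP}{\mathsf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title{Homogeneous and stationary solutions of the Navier--Stokes equations
on $\R^3$ with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global, spatially homogeneous martingale solutions of the
incompressible Navier--Stokes equations on the whole space $\R^3$ driven by
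space-time white noise, for every homogeneous initial law of finite mean energy.
If a linear friction is present, however small, we also construct solutions which
are stationary in both space and time. The noise need not be weak. The solutions
are limits of Galerkin approximations on large tori. They are obtained from an
energy inequality per unit volume whose constant is independent of the volume,
the ultraviolet cut-off and the friction. The proof combines a convex modification
of the kinetic energy with an analysis of the Reynolds stress in frames moving
with the fluid.
\end{abstract}

{\bf AMS Classification Numbers:} 35Q30, 60H15, 60H17, 76D06, 76F05

\section{Introduction}

In this paper we construct global solutions and statistically steady states of
the incompressible Navier--Stokes equations on $\R^3$ when the force is a
space-time white noise. We first recall where the problem comes from, and why the
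whole space is its natural setting.

Since the work of G.~I. Taylor and A.~N. Kolmogorov, a turbulent fluid far from
walls has been described by a random velocity field which is homogeneous, that is,
whose law is invariant under translations. Such a field does not decay at
infinity, and its energy has to be counted per unit volume. To maintain the motion
one stirs the fluid by a homogeneous Gaussian force which is white in time.
D. Forster, D. Nelson and M. Stephen \cite{FNS}, and C. DeDominicis and P. Martin
\cite{DM}, studied forces with power-law spectra by renormalization group methods.
The flat spectrum (Model B of \cite{FNS}) leads, once the ultraviolet cut-off is
removed, to
\begin{equation}\label{NS}
\partial_tu+\dv(u\otimes u)+\nabla p=\triangle u-\gamma u+\partial_tW,
\qquad \dv u=0,\qquad x\in\R^3 .
\end{equation}
Here $\partial_tW$ is an $\R^3$-valued space-time white noise, and we allow a
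friction $\gamma\ge0$. A viscosity $\nu$ and a noise amplitude $\varsigma$ can both
be set to one by taking $\nu^3/\varsigma^2$ as the unit of length and adjusting the
unit of time. The same change of units turns the unit torus into a torus of side
$L=\varsigma^2/\nu^3$. Hence the infinite volume limit is also the limit of
vanishing viscosity, observed at the scale $\nu^3/\varsigma^2$.

For forces which inject energy at a finite rate, the mathematical theory rests on
the energy inequality of J. Leray \cite{Le}. Martingale solutions and stationary
solutions in bounded domains were constructed by F. Flandoli and D. Gatarek
\cite{FG}. For stationary solutions of finite total energy on $\R^3$ with friction,
see \cite{BF}. Homogeneous solutions were constructed by M. Vishik and A. Fursikov
\cite{VF} from periodic approximations (see also \cite{FT}), and homogeneous,
spatially regular noise was treated in \cite{CP} and \cite{Ba}. What makes the
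periodic approximation work is that the energy inequality, divided by the volume,
does not depend on the period.

White noise injects energy at an infinite rate, even per unit volume, and the
velocity is only a distribution. On the two-dimensional torus G. Da Prato and
A. Debussche \cite{DD} obtained global solutions by using an explicit Gaussian
invariant measure. M. Hairer and T. Rosati \cite{HR} gave a proof by energy
estimates, and M. Hairer and W. Zhao \cite{HZ} proved bounds uniform in time for
noises of the same regularity which are weak at high frequencies. In three
dimensions the velocity has regularity just below $-1/2$, and no explicit invariant
measure is available. On the torus, R. Zhu and X. Zhu \cite{ZZ} constructed local
solutions by regularity structures and paracontrolled calculus. M. Hofmanov\'a,
R. Zhu and X. Zhu \cite{HZZ} then constructed infinitely many global solutions,
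again on the torus, by convex integration. Their solutions do not come from bounds
on the regularized equations, and they point to the lack of a global energy estimate
and of an invariant measure. On $\R^3$ we know of no earlier existence result for
(\ref{NS}), even for short times.

\begin{rem}
Infinite volume brings two difficulties of its own.
\begin{enumerate}
\item The existence time in \cite{ZZ}, the stopping times in \cite{HZZ} and the
frequency thresholds in \cite{HR,HZ} are chosen in terms of norms of the noise or
of the solution over the whole torus. On $\R^3$ these norms are almost surely
infinite.
\item For the $\Phi^4_3$-model one reaches infinite volume by means of weights,
whose errors are absorbed by the nonlinear damping \cite{GH}. In (\ref{NS}) a
weight produces a cubic energy flux and a nonlocal pressure term, and nothing
absorbs them. One needs an estimate per unit volume. Such an estimate can use
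neither Sobolev's embedding nor Poincar\'e's inequality, since for the normalized
measure both degenerate as $L\to\infty$.
\end{enumerate}
\end{rem}

We prove an estimate of this kind. Let $u$ solve a Galerkin approximation of
(\ref{NS}) on the torus of side $L\ge1$, and let $\Delta_j$ be the Littlewood--Paley
blocks. We write $u=a+v$ in such a way that $|\Delta_ja|\le Cj2^{j/2}$ everywhere and
\begin{equation}\label{intro}
E\|v(T)\|_{L^2}^2+\int_0^TE\big(\|\nabla v\|_{L^2}^2+\gamma\|v\|_{L^2}^2\big)dt
\le C\big(E\|u(0)\|_{L^2}^2+T\big).
\end{equation}
The norms are taken per unit volume, and $C$ does not depend on $L$, $\gamma$, $T$
or the ultraviolet cut-off (Theorem \ref{thm:energy}). We then remove the cut-off
and let $L\to\infty$. This gives a global homogeneous solution of (\ref{NS}) for
every $\gamma\ge0$ and every homogeneous initial law of finite mean energy, and a
homogeneous stationary solution for every $\gamma>0$ (Theorem \ref{thm:main}).

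The proof has two ingredients. The first is a convex functional $\cE(u)$, which is
roughly the squared $L^2$-distance from $u$ to a ball in a Besov space. Its gradient
is $v$. A Lyapunov function defined by minimizing over splittings of this type
appears in \cite{HZ}, as does the treatment of the low modes of the noise by
It\^o's formula. Our functional is twice differentiable and is built from integrals
of pointwise quantities. We can therefore apply It\^o's formula to the functional
itself, and no threshold has to be adapted to the solution. One term is left over,
the low-frequency part of the stress $a\otimes a$.

The second ingredient handles this term. In a frame which follows a trajectory of
the mollified velocity, the noise is again white. We show that in such a frame the
small-scale stress is, up to a small error, a function of the noise near the
trajectory. Incompressibility then gives a square-root cancellation between
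different trajectories. That sweeping by large eddies should be removed is an idea
of R. Kraichnan \cite{Kr}, and moving frames were used for this purpose by
V. Belinicher and V. L'vov \cite{BL}. In deterministic regularity theory,
trajectories of the mollified velocity were used by A. Vasseur \cite{Va}. Once
(\ref{intro}) is known, we pass to infinite volume as in \cite{VF}. The stationary
solution is obtained from stationary finite-dimensional approximations, as in
\cite{FG} and, for singular equations, in \cite{AK} and \cite{GH}.

The paper is arranged as follows. Section \ref{sec:blocks} is deterministic. It
fixes notation and introduces the functional $\cE$. In Section \ref{sec:frame} we
study the approximating equation in a moving frame and estimate the stress. In
Section \ref{sec:main} we prove the energy inequality and pass to the limit. Two
general facts used in that passage are placed in the Appendix.

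\section{Dyadic blocks and estimates of functions}\label{sec:blocks}

Let $L\ge1$ and $\Lambda=(\R/L\mathbb Z)^3$. We regard functions on $\Lambda$ as
periodic functions on $\R^3$. The norms $\|\cdot\|_{L^p}$ and the product
$\langle\cdot,\cdot\rangle$ refer to the \emph{normalized} measure $L^{-3}dx$, while
the pairing $(\cdot,\cdot)$ refers to $dx$. We denote by $\LP$ the Leray projection,
which is the identity on constants. On $\R^3$ we use the weight
$w(x)=(1+|x|)^{-4}$ and the spaces $L^p_w=L^p(\R^3,w\,dx)$.

Fix radial functions $\chi,\theta\in C_c^\infty(\R^3;[0,1])$ such that $\chi=1$ for
$|\xi|\le1$, $\chi=0$ for $|\xi|\ge2$, $\theta(0)=1$ and $\theta=0$ for $|\xi|\ge1$.
\emph{Constants $C,c>0$ depend only on $\chi$ and $\theta$}, unless a subscript
indicates more. We set
\[
\kappa=10^{-4},\qquad h_j=2^{(1/2+\kappa)j}.
\]
Let $S_j=\chi(2^{-j}D)$ for $j\ge0$, let $S_j=0$ for $j<0$, and put
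\[
\Delta_j=S_j-S_{j-1},\qquad
\widetilde\Delta_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1},\qquad f_j=\Delta_jf .
\]
These operators act on periodic functions by convolution over $\R^3$. Hence
Bernstein's inequalities (see \cite{BCD}) hold uniformly in $L$. In particular,
$\|\nabla f_j\|_{L^p}$ is comparable to $2^j\|f_j\|_{L^p}$ for $j\ge1$. Define
\[
\pi_l(f)=S_{l-3}f\otimes f_l+f_l\otimes S_{l-3}f,\qquad
\sigma_l(f)=\sum_{l'\vee l''=l,\ |l'-l''|\le2}f_{l'}\otimes f_{l''} .
\]
Then $S_nf\otimes S_nf=\sum_{l\le n}(\pi_l(f)+\sigma_l(f))$, and the Fourier supports
show that
\begin{equation}\label{bony}
\Delta_j\pi_l(f)=0\ \text{ if }|l-j|>2,\qquad
\Delta_j\sigma_l(f)=0\ \text{ if }l<j-2 .
\end{equation}
For $z=(s,y)\in[0,\infty)\times\R^3$ we write $|z|=\sqrt s+|y|$.

\begin{lem}\label{lem:kernel}
\begin{enumerate}
\item Let $m\ge2$, $\gamma\ge0$, $N\ge0$ and $p\ge1$. The kernels $K_m(z)$ of
$e^{s(\triangle-\gamma)}\widetilde\Delta_m\LP\dv$ and $K_m'(z)$ of
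$e^{s(\triangle-\gamma)}\Delta_m\LP\dv$ are bounded by $C_p2^{4m}(1+2^m|z|)^{-p}$.
The kernel of $e^{s(\triangle-\gamma)}\Delta_m\LP\theta(2^{-N}D)$ is bounded by
$C_p2^{3m}(1+2^m|z|)^{-p}$.
\item For $\phi\in\mathcal S(\R^3;\R^3)$ we have $|\nabla\LP\phi|\le C_\phi w$. For
$j\ge0$ the operator $D_j=\Delta_j\LP\dv$ is bounded on $L^1_w$, and
$\|D_jF\|_{L^1}\le C2^j\|\Delta_j(F-\mathsf c)\|_{L^1}$ for every periodic matrix
field $F$ and every constant matrix $\mathsf c$.
\end{enumerate}
\end{lem}

\begin{proof}
In the variable $\eta=2^{-m}\xi$, each symbol in (i) is
$e^{-\gamma s-4^ms|\eta|^2}$ times a function from a bounded subset of $C_c^\infty$
of a fixed annulus, with an extra factor $2^m$ in the first two cases. Integration
by parts gives (i). The kernel of $\nabla\LP$ is homogeneous of degree $-4$ and
smooth away from the origin, which gives the first claim of (ii). The other two
follow from $w*w\le Cw$ and $D_j=(\widetilde\Delta_j\LP\dv)\Delta_j$.
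\end{proof}

The first of the next two inequalities is a variant of the nonlinear Bernstein
inequality (cf.\ \cite{Pl}). The second is a commutator estimate of the type used in
\cite{CET}.

\begin{lem}\label{lem:ineq}
Let $f$ be a smooth divergence-free field on $\Lambda$, $j\ge1$ and
$\varepsilon>0$. Then
\begin{align}
\big\langle(|f_j|+\varepsilon)^{-1},|\nabla f_j|^2\big\rangle
&\ge c4^j(\|f_j\|_{L^1}-\varepsilon),\label{bern}\\
\|\LP\Delta_j(f\cdot\nabla f)-f\cdot\nabla f_j\|_{L^1}
&\le C2^{-j}\|\nabla f\|_{L^2}^2 .\label{comm}
\end{align}
\end{lem}

\begin{proof}
Let $I$ be the left-hand side of (\ref{bern}) and $Y=\|f_j\|_{L^1}$. The
inequalities of Bernstein and Cauchy--Schwarz give
$c4^jY^2\le\|\nabla f_j\|_{L^1}^2\le I(Y+\varepsilon)$, and (\ref{bern}) follows.

Let $\psi$ be the matrix kernel of $\LP\Delta_j$ and $\delta_yf=f(\cdot-y)-f$. Since
$\dv f=0$, the function in (\ref{comm}) equals
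$\sum_i\int_{\R^3}\partial_i\psi(y)\,(\delta_yf^i)\,\delta_yf\,dy$. Now use
$\|\delta_yf\|_{L^2}\le|y|\|\nabla f\|_{L^2}$ and
$\int|y|^2|\nabla\psi|dy\le C2^{-j}$.
\end{proof}

We now introduce the modified energy. Let $N\ge J\ge10$ be integers and let
$R\ge4^{N+1}$. Let $\cH=\cH_{L,R}$ be the space of real divergence-free
trigonometric polynomials on $\Lambda$ with frequencies $|\xi|\le R$, with the
product $\langle\cdot,\cdot\rangle$, and let $\Pi$ be the orthogonal projection onto
$\cH$. Put $\theta_N=\theta(2^{-N}D)$. For a constant $\lambda\ge1$ to be chosen, set
\[
g_j=\lambda2^{j/2}\quad(j\le N),\qquad g_j=\lambda2^{N/2}4^{N-j}\quad(j>N).
\]
Define even convex functions $b_j\in C^2(\R)$ by $b_j(0)=b_j'(0)=0$ and
\[
1+b_j''(x)=\max\Big\{1,\frac{g_j}{|x|+8^{-j}}\Big\}.
\]
Note that $|b_j'|\le g_j\log^+(8^jg_j)$. We apply $b_j'$ to vectors componentwise.
On $\cH$ let
\[
\Psi(v)=\frac12\|v\|_{L^2}^2+\sum_{j=J}^{2N}\sum_{i=1}^3\langle b_j(v_j^i),1\rangle,
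\qquad
\cE(u)=\sup_{v\in\cH}\{\langle u,v\rangle-\Psi(v)\}.
\]

\begin{prop}\label{prop:split}
One can fix $\lambda$, depending only on $\chi$, so that the following holds.
\begin{enumerate}
\item Every $u\in\cH$ can be written in a unique way as
\begin{equation}\label{split}
u=a+v,\qquad v\in\cH,\qquad a=\sum_{j=J}^{2N}\LP\Delta_jb_j'(v_j).
\end{equation}
The map $u\mapsto v$ is continuous and commutes with translations. We have
$|a_j|\le Cjg_j\le Ch_j$ for all $j$, and $a_j=0$ unless $J-1\le j\le2N+1$.
\item The functional $\cE$ is of class $C^2$ and its gradient at $u$ is $v$. Moreover,
\[
\|v\|_{L^2}^2\le2\cE(u)\le\|u\|_{L^2}^2,\qquad \langle u,v\rangle\ge\|v\|_{L^2}^2 .
\]
\item Let $(\mathsf e^\alpha)$ be an orthonormal basis of $L^2(\Lambda,dx;\R^3)$ and
$f^\alpha=\LP\theta_N\mathsf e^\alpha$. Then
\[
\langle\triangle u,v\rangle+\frac12\sum_\alpha\cE''(u)(f^\alpha,f^\alpha)
\le C8^J-\frac12\|\nabla v\|_{L^2}^2-c\sum_{j=J}^{2N}4^jg_j\|v_j\|_{L^1}.
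\]
\item $|\langle u\cdot\nabla u,v\rangle|\le CJ2^{-J/2}\|\nabla v\|_{L^2}^2
+|\langle a\otimes a,\nabla v\rangle|$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $\Psi$ is $C^2$, strongly convex and translation invariant, and
(\ref{split}) says that $u=\nabla\Psi(v)$. So $\nabla\Psi$ is a $C^1$-diffeomorphism
of $\cH$ with inverse $\nabla\cE$, and $\cE''(u)=\Psi''(v)^{-1}$. The bounds in (i)
follow from the bound on $b_j'$. Those in (ii) follow from
$\cE(u)=\langle u,v\rangle-\Psi(v)$ and $0\le b_j(x)\le xb_j'(x)$.

We prove (iii) with constants which at first do not depend on $\lambda$. Since
$\sum_j\|f_j\|_{L^2}^2\le\|f\|_{L^2}^2$, we have for $f\in\cH$
\begin{equation}\label{hess}
\Psi''(v)(f,f)\ge\frac12\|f\|_{L^2}^2
+\frac12\sum_{j=J}^{2N}\Big\langle\frac{g_j}{|v_j|+8^{-j}},|f_j|^2\Big\rangle .
\end{equation}
Differentiating (\ref{split}) in space and using (\ref{bern}), we obtain
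\[
-\langle\triangle u,v\rangle=\sum_i\Psi''(v)(\partial_iv,\partial_iv)
\ge\frac12\|\nabla v\|_{L^2}^2+c\sum_{j=J}^{2N}4^jg_j\|v_j\|_{L^1}-C\lambda .
\]
For $f=f^\alpha$ we have $S_Nf=f$, so that
$\langle f,f'\rangle=\langle S_{J-1}f,f'\rangle
+\sum_{j=J}^N\langle\widetilde\Delta_jf,f'_j\rangle$. By (\ref{hess}),
\begin{align*}
\cE''(u)(f,f)&=\sup_{f'\in\cH}\{2\langle f,f'\rangle-\Psi''(v)(f',f')\}\\
&\le2\|S_{J-1}f\|_{L^2}^2
+2\sum_{j=J}^Ng_j^{-1}\big\langle|v_j|+8^{-j},|\widetilde\Delta_jf|^2\big\rangle .
\end{align*}
Counting Fourier modes and using $L\ge1$, we find that
$\sum_\alpha|\widetilde\Delta_jf^\alpha(x)|^2$ and $\sum_\alpha|S_jf^\alpha(x)|^2$ are
at most $C8^j$ at every point $x$. Since $8^jg_j^{-1}=\lambda^{-2}4^jg_j$ for $j\le N$,
\[
\sum_\alpha\cE''(u)(f^\alpha,f^\alpha)
\le C8^J+C\lambda^{-2}\sum_{j=J}^N4^jg_j\|v_j\|_{L^1}.
\]
Fixing $\lambda$ large gives (iii).

For (iv), note that $\langle u\cdot\nabla v,v\rangle=0$. Hence
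$\langle u\cdot\nabla u,v\rangle=-\langle v\cdot\nabla v,a\rangle
-\langle a\otimes a,\nabla v\rangle$. By the chain rule and $\dv v=0$ we have
$\langle v\cdot\nabla v_j,b_j'(v_j)\rangle=0$. Therefore
\[
\langle v\cdot\nabla v,a\rangle
=\sum_{j=J}^{2N}\big\langle\LP\Delta_j(v\cdot\nabla v)-v\cdot\nabla v_j,\,
b_j'(v_j)\big\rangle ,
\]
and we conclude by (\ref{comm}) and $|b_j'|\le Cj2^{j/2}$.
\end{proof}

\section{The approximating equation in a moving frame}\label{sec:frame}

Let $W$ be a cylindrical Wiener process on $L^2(\Lambda,dx;\R^3)$, defined on a
filtered probability space $(\Omega,(\cF_t),\mathbb P)$. We consider the stochastic
differential equation in $\cH$
\begin{equation}\label{gal}
du=\big(\triangle u-\gamma u-\Pi\dv(u\otimes u)\big)dt+\LP\theta_N\,dW ,
\end{equation}
where $u(0)$ is $\cF_0$-measurable and $E\|u(0)\|_{L^2}^2<\infty$. The nonlinear term
conserves energy. Hence there is a unique global solution, and
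\begin{equation}\label{basic}
E\|u(T)\|_{L^2}^2+2\int_0^TE\big(\|\nabla u\|_{L^2}^2+\gamma\|u\|_{L^2}^2\big)dt
\le E\|u(0)\|_{L^2}^2+C8^NT .
\end{equation}
We split $u(t)=a(t)+v(t)$ by (\ref{split}) and write $\sigma_n=\sigma_n(a)$. The aim
of this section is to estimate the low frequencies of $\sigma_n$. Throughout, $J$ is
larger than a suitable constant, and $C$ does not depend on $J$.

Fix $T>0$. We make $\overline\Omega=[0,T]\times\Lambda\times\Omega$ a probability
space with the measure $T^{-1}dt\otimes L^{-3}dx\otimes\mathbb P$. Its expectation
is denoted by $\overline E$ and its $L^p$-norms by $\|\cdot\|_p$. Put
\[
M=1+\|\nabla v\|_2+\big(T^{-1}E\|u(0)\|_{L^2}^2\big)^{1/2}.
\]
For a random variable $F$ on $\overline\Omega$ we write
\[
F=O(\alpha;\beta)\qquad\text{if}\qquad\|(|F|-C\alpha)_+\|_2\le C\beta .
\]
Equivalently, $F$ is the sum of a term bounded by $C\alpha$ and a term of $L^2$-norm
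at most $C\beta$. Such bounds can be summed, and integrated against kernels. Finally
let
\begin{gather*}
G_{j,n}=2^{5j/4-n/4+5\kappa n},\qquad
\Xi=\max_{J-1\le n\le2N+1}\ \max_{1\le j\le n+2}
2^{n/40}\big\|(|\Delta_j\sigma_n|-G_{j,n})_+\big\|_2,\\
Q=M+\Xi .
\end{gather*}
Both $M$ and $\Xi$ are finite. We shall bound $\Xi$ by a small multiple of $Q$. Note
that $\sum_{n\ge j-2}G_{j,n}\le C2^{(1+5\kappa)j}$.

Fix $n$ with $J-1\le n\le2N+1$, and define
\[
k=\lceil15n/16\rceil,\quad m_0=\lceil5n/8\rceil,\quad
r=2^{-5n/8},\quad\rho=2^{-(1-\kappa)k},\quad r_0=2^{-(1-\kappa)n}.
\]
Then $r^{-3/2}\le2^k\le2r^{-3/2}$. Since $J$ is large, we also have
$5\le m_0\le k-16$, $k\le n-7$, $r_0\le20\rho\le r\le1/4$ and $rh_k\le1$.

Let $X_t(x)$ solve $\partial_tX_t=S_ku(t,X_t)$, $X_0=x$. This flow is adapted, of
class $C^1$ in $t$, and preserves the Lebesgue measure on $\Lambda$. For a random
field $f$ and $z=(s,y)$ we define a random variable on $\overline\Omega$ by
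\[
\tilde f(z)=f\big(t-s,X_{t-s}(x)+y\big),
\]
with the convention that all such quantities vanish when $s>t$. Fourier multipliers
act on $\tilde f$ in the variable $y$. Preservation of the measure gives
\begin{equation}\label{pres}
\|\tilde f(z)\|_p\le\|f\|_p\quad\text{for all }z,\qquad
\tilde f(0)\text{ has the same law as }f .
\end{equation}
The velocity relative to the frame is $A+V$, where
\[
A(s,y)=\tilde a(s,y)-S_k\tilde a(s,0),\qquad V(s,y)=\tilde v(s,y)-S_k\tilde v(s,0).
\]
By (\ref{pres}), $\|\tilde v(s,y)-\tilde v(s,y')\|_2\le|y-y'|M$. Hence
\begin{equation}\label{AV}
\begin{gathered}
|S_lA|\le Ch_{l\vee k},\qquad \|S_kV(s,y)\|_2\le C|y|M,\\
\|V(s,y)\|_2\le C(|y|+2^{-k})M,\qquad\|\nabla V(z)\|_2\le M .
\end{gathered}
\end{equation}

For each fixed $x$, L\'evy's theorem shows that
\[
W^x_t(\phi)=\int_0^t\big(\phi(\cdot-X_{\tau}(x)),dW_{\tau}\big)
\]
is a cylindrical $(\cF_t)$-Wiener process. We take versions jointly measurable in
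$(t,x,\omega)$. Let $Z^x$ be the Ornstein--Uhlenbeck process
\[
Z^x(t)=\int_0^te^{(t-\tau)(\triangle-\gamma)}\LP\theta_N\,dW^x_\tau,
\qquad\text{and put}\qquad Z_m(s,y)=\Delta_mZ^x(t-s,y).
\]
Applying the product rule to each Fourier mode, we see that
$u^x(t)=u(t,X_t(x)+\cdot)$ solves (\ref{gal}) with $W^x$ in place of $W$, and with
$u^x-\partial_tX_t(x)$ in place of $u$ in the quadratic term. For $m\le2N+1$ we have
$\Delta_m\Pi=\Delta_m\LP$. Thus for $m_0\le m\le2N+1$ Duhamel's formula reads
\begin{equation}\label{duh}
\tilde a_m+\tilde v_m=I_m+Z_m-K_m*\Delta_m\big((A+V)\otimes(A+V)\big).
\end{equation}
Here $I_m(s,y)=(e^{(t-s)(\triangle-\gamma)}\Delta_mu(0))(x+y)$, and
\[
(K*F)(z)=\int_{[0,\infty)\times\R^3}K(z')F(z\oplus z')dz',\qquad
(s,y)\oplus(s',y')=(s+s',y-y').
\]
We have $|z\oplus z'|\le|z|+|z'|$. By Lemma \ref{lem:kernel},
$\int(|K_m|+|K'_m|)(1+2^m|z|)^pdz\le C_p2^{-m}$.

For $0<\ell\le1/4$ let $\cG_\ell$ be the completed $\sigma$-field on $\overline\Omega$
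generated by $t$ and by the variables
\[
W^x_t(\phi)-W^x_{(t-s)_+}(\phi),\qquad 0\le s\le\ell^2,\quad
\phi\in L^2(\{|y|\le\ell\};\R^3).
\]
It records the noise in a cylinder around the trajectory. Given $(t,x)$, the law of
these variables does not depend on $x$.

\begin{lem}\label{lem:OU}
Let $m\ge2$. Given $(t,x)$, both $Z_m(z)$ and $\overline E(Z_m(z)|\cG_\ell)$ are
centered Gaussian with variance at most $C2^m$. In particular $Z_m(z)=O(h_m;2^{-m})$.
If $|z|\le\ell/2$, then for every $p\ge1$
\[
\|Z_m(z)-\overline E(Z_m(z)|\cG_\ell)\|_2\le C_p2^{m/2}(2^m\ell)^{-p}.
\]
\end{lem}

\begin{proof}
The variable $Z_m(z)$ is a Wiener integral with respect to $W^x$ of the
periodization of the last kernel in Lemma \ref{lem:kernel}(i). Its conditional
expectation is the integral over the cylinder. The periodized kernel is bounded by
$C8^m$, and its absolute value has space-time integral at most $C4^{-m}$. If
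$|z|\le\ell/2$ and $z\oplus z'$ is outside the cylinder, then $|z'|\ge\ell/2$. So the
integral outside the cylinder is at most $C_p4^{-m}(2^m\ell)^{-2p}$. The assertions
follow from It\^o's isometry and the Gaussian tail bound.
\end{proof}

The next lemma is the source of the cancellation in the stress. For a random
variable $F$ on $\overline\Omega$ we define the field $F^\flat$ by
$F^\flat(t,X_t(x))=F(t,x)$.

\begin{lem}\label{lem:av}
Let $F$ be bounded and $\cG_\ell$-measurable, and let
$\mathsf c(t)=\overline E(F|t)$. Then for $j\ge0$
\[
\Delta_j(F^\flat-\mathsf c)
=Y+O\big(\|F\|_\infty\ell^22^jh_k;\ \|F\|_\infty\ell^2M\big),
\]
where $\|Y\|_p\le C_p\|F\|_\infty(2^j\ell)^{5/4}$ for all $2\le p<\infty$.
\end{lem}

\begin{proof}
We may assume that $F$ is scalar, $\mathsf c=0$ and $|F|\le1$. Let $\psi_j$ be the
kernel of $\Delta_j$ and $\psi_j^\Lambda$ its periodization. By (\ref{pres}) it
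suffices to consider
\[
\Delta_jF^\flat(t,X_t(x))=\int_\Lambda\psi_j^\Lambda(X_t(x)-X_t(x'))F(t,x')dx' .
\]
Let $t_0=(t-\ell^2)_+$, and define
\[
Y=\int_\Lambda\vartheta(x')F(t,x')dx',\qquad
\vartheta(x')=\psi_j^\Lambda(X_{t_0}(x)-X_{t_0}(x')).
\]
Differentiate $\psi_j^\Lambda(X_\tau(x)-X_\tau(x'))$ in $\tau\in[t_0,t]$ and change
variables by $X_\tau$. This shows that the two integrals differ by at most
\[
\int_0^{\ell^2}\!\!\int_{\R^3}|\nabla\psi_j(y)|\,|S_k(A+V)(s,y)|\,dy\,ds ,
\]
which is $O(\ell^22^jh_k;\ell^2M)$ by (\ref{AV}).

To estimate $Y$, fix $(t,x)$. The variable $F(t,x')$ is a functional, the same for
all $x'$, of the increments of $W^{x'}$ on $[t_0,t]\times\{|y|\le\ell\}$. Apply the
martingale representation theorem to this functional. We get predictable integrands
$\Gamma^{x'}_\tau$, supported in $\{|y|\le\ell\}$ and measurable in $x'$, with
\[
F(t,x')=\int_{t_0}^t\big(\Gamma^{x'}_\tau(\cdot-X_\tau(x')),dW_\tau\big).
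\]
Let $q(x')=\int_{t_0}^t(\Gamma^{x'}_\tau,\Gamma^{x'}_\tau)d\tau$. As $|F|\le1$, the
Burkholder--Davis--Gundy inequality gives $E(q(x')^{p/2}|\cF_{t_0})\le C_p$.

The weight $\vartheta$ is bounded and $\cF_{t_0}$-measurable. By the stochastic
Fubini theorem, $Y$ is a stochastic integral with quadratic variation
\[
\int_{t_0}^t\!\int_\Lambda\Big|\int_\Lambda\vartheta(x')
\Gamma_\tau^{x'}(y-X_\tau(x'))dx'\Big|^2dy\,d\tau
\le C\ell^3\int_\Lambda\vartheta(x')^2q(x')dx' .
\]
Here we used the Cauchy--Schwarz inequality: for fixed $\tau$ and $y$, the set of $x'$
for which $X_\tau(x')$ is within distance $\ell$ of $y$ has measure $C\ell^3$. Moreover
$\int\vartheta^2dx'=\int(\psi_j^\Lambda)^2dy\le C8^j$. The conditional inequalities of
Burkholder--Davis--Gundy and Minkowski now give $\|Y\|_p\le C_p(2^j\ell)^{3/2}$. Since
also $|Y|\le C$, the lemma follows.
\end{proof}

Next we show that $a$ nearly satisfies a closed equation in the frame. Put
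\[
e_m=2^{-m}(1+rh_m),\qquad d_m=2^{5\kappa(m\vee k)+(k-m)_+/2}.
\]
By (\ref{bony}), and since $A-\tilde a$ is constant in $y$, we have for $m\ge m_0$
\begin{equation}\label{AA}
\Delta_m(A\otimes A)=\sum_{|l-m|\le2}\Delta_m\big(S_{l-3}A\otimes\tilde a_l
+\tilde a_l\otimes S_{l-3}A\big)+\sum_{l\ge m-2}\Delta_m\tilde\sigma_l .
\end{equation}

\begin{lem}\label{lem:closed}
For $m_0\le m\le2N+1$ and $|z|\le r$,
\begin{align}
\big\|\big(\tilde a_m-Z_m+K_m*\Delta_m(A\otimes A)\big)(z)\big\|_2&\le Ce_mQ,
\label{closed}\\
\tilde a_m(z)-Z_m(z)&=O(d_m;e_mQ).\label{first}
\end{align}
\end{lem}

\begin{proof}
By (\ref{AV}), (\ref{AA}) and the definition of $\Xi$, at every point we have
$\Delta_m(A\otimes A)=O(h_mh_{m\vee k}+2^{(1+5\kappa)m};\Xi)$. Hence
\begin{equation}\label{KAA}
K_m*\Delta_m(A\otimes A)(z)=O(d_m;2^{-m}\Xi),
\end{equation}
and (\ref{first}) will follow from (\ref{closed}).

We estimate the other terms in (\ref{duh}). The norms $\|\tilde v_m(z)\|_2$ and
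$\|I_m(z)\|_2$ are at most $C2^{-m}M$. For the mixed terms we write
$A=S_{m+2}A+\sum_{l\ge m+3}\tilde a_l$. If $l\ge m+3$, then
$\Delta_m(V\otimes\tilde a_l)=\Delta_m((1-S_{l-3})\tilde v\otimes\tilde a_l)$, which has
norm at most $C2^{-l}h_lM$. Together with (\ref{AV}) and $2^{-m}\le r$, this gives
\[
\|\Delta_m(V\otimes A+A\otimes V)(s,y)\|_2\le C\big(1+(|y|+r)h_{m\vee k}\big)M .
\]
Since $rh_k\le1$, the convolution of this term with $K_m$ has norm at most $Ce_mM$
at $z$.

There remains $Y=K_m*\Delta_m(V\otimes V)(z)$, for which we first get only an
$L^1$-bound. By (\ref{AV}), $\|\nabla(V\otimes V)(s,y)\|_1\le C(|y|+r)M^2$. Writing
$\Delta_m=(\Delta_m\triangle^{-1}\dv)\nabla$, we obtain $\|Y\|_1\le C4^{-m}rM^2$. On
the other hand, every other term in (\ref{duh}) is $O(h_m;e_mQ)$. For $Z_m$ this is
Lemma \ref{lem:OU}. For (\ref{KAA}) it holds because $k\le3m/2+1$, so that
$d_m\le Ch_m$. Therefore $Y=O(h_m;e_mQ)$ as well, and
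\[
\|Y\|_2\le\|\,|Y|\wedge Ch_m\|_2+Ce_mQ\le C(h_m\|Y\|_1)^{1/2}+Ce_mQ\le Ce_mQ .
\qedhere
\]
\end{proof}

We measure how far a variable is from being determined by the nearby noise by the
seminorm
\[
[F]=\|F-\overline E(F|\cG_r)\|_2 .
\]
Clearly $[F]\le\|F\|_2$. Comparing $F\otimes F'$ with the product of the conditional
expectations, we get
\begin{equation}\label{leib}
[F\otimes F']\le\|F\|_\infty[F']+\|F'\|_\infty[F].
\end{equation}

\begin{lem}\label{lem:local}
We have $[\tilde\sigma_n(0)]\le C2^{-n/20}Q$.
\end{lem}

\begin{proof}
All the bounds on $\tilde a_m$ below are trivial for $m>2N+1$. By (\ref{first}) and
Lemma \ref{lem:OU},
\begin{equation}\label{st0}
[\tilde a_m(z)]\le C\big(d_m+h_m(2^mr)^{-5}\big)Q,\qquad m\ge m_0,\quad|z|\le r/2 .
\end{equation}
Write $\nabla\tilde a_m=\nabla\widetilde\Delta_m\tilde a_m$, and use
$|\tilde a_m|\le Ch_m$ where (\ref{st0}) does not apply. Then for $|z|\le r/4$ the
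seminorm $[\nabla\tilde a_m(z)]$ is at most $C2^m$ times the right-hand side of
(\ref{st0}). For $m<m_0$ we use $|\nabla\tilde a_m|\le C2^mh_m$. Summing over $m\le k$
gives $[\nabla S_k\tilde a(z)]\le C(2^{(1+5\kappa)k}+r^{-3/2-\kappa})Q$. Since
$r^{-3/2}\le2^k$ and $S_kA(s,0)=0$, it follows that
\begin{equation}\label{low}
[S_kA(s,y)]\le C|y|2^{(1+5\kappa)k}Q,\qquad|(s,y)|\le r/4 .
\end{equation}

Let $\beta_i=i/10-5\kappa$. We claim that for $i=0,\dots,4$
\begin{equation}\label{ind}
[\tilde a_m(z)]\le C2^{-\beta_im}Q,\qquad m\ge k-16+4i,\quad|z|\le(5-i)\rho .
\end{equation}
For $m\ge k-16$ we have $2^mr\ge c2^{m/3}$ and $2^m\rho\ge c2^{\kappa m}$. The first of
these inequalities and (\ref{st0}) give the case $i=0$. By Lemma \ref{lem:OU} it also
gives $[Z_m(z)]\le C2^{-m}$ for $|z|\le5\rho$.

Suppose that (\ref{ind}) holds for some $i\le4$, and put $q=1/2-i/10$. Let
$m\ge k-12+4i$, $|z|\le(4-i)\rho$ and $1\le\mu\le4$. We insert (\ref{AA}) into
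(\ref{closed}) and divide the terms into two groups.

The terms $\Delta_m\tilde\sigma_l$ with $l>\mu m$ are estimated in $\|\cdot\|_2$, by the
definition of $\Xi$. After convolution with $K_m$ they contribute at most
$C2^{-m}(\sum_{l>\mu m}G_{m,l}+\Xi)$.

In the other terms we merge $\Delta_m$ with $K_m$, which gives the kernel $K'_m$. The
integrands are bounded by $C2^{5m}$. Since $2^m\rho\ge c2^{\kappa m}$, the region
$|z'|>\rho$ contributes at most $C2^{-m}$. On $|z'|\le\rho$ we use (\ref{leib}), and we
apply (\ref{ind}) to the factors $\tilde a_l$, all of which have $l\ge m-4$. For
instance $[\tilde\sigma_l]\le Ch_l2^{-\beta_il}Q=C2^{(q+6\kappa)l}Q$ there. Altogether,
\begin{equation}\label{step}
\begin{split}
[\tilde a_m(z)]\le{}&CQ\big(e_m+2^{(q+6\kappa-1)m}+2^{(\mu(q+6\kappa)-1)m}
+2^{(1/4-\mu/4+20\kappa)m}\big)\\
&+Ch_m\max_{|l-m|\le2}\int_{|z'|\le\rho}|K'_m(z')|\,[S_{l-3}A(z\oplus z')]\,dz' .
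\end{split}
\end{equation}

Let $i\le3$. The field $S_{l-3}A$ differs from $S_kA$ by blocks $\tilde a_{l'}$ with
$k-16\le l'\le m\vee k$. By (\ref{low}) and the case $i=0$, its seminorm is at most
$C2^{6\kappa m}Q$. So the last line of (\ref{step}), like $e_mQ$, is at most
$C2^{-(1/2-7\kappa)m}Q$. Choose $\mu=7/2-4q$. Since $5q/2-4q^2\le25/64$, the three
exponents in the first line of (\ref{step}) are at most $q-39/64+24\kappa$. This is
less than $q-3/5+5\kappa=-\beta_{i+1}$. Hence (\ref{ind}) holds for $i+1$, and the
claim is proved.

Finally we use (\ref{step}) with $i=4$, $\mu=4$, $z=0$ and $n-2\le m\le n$. The first
line is at most $C2^{-(3/5-24\kappa)n}Q$. Now $l-3\ge k$, so (\ref{low}) and
(\ref{ind}) give
\[
[S_{l-3}A(s,y)]\le C\big(|y|2^{(1+5\kappa)k}+2^{-\beta_4k}\big)Q,\qquad|(s,y)|\le\rho .
\]
Thus the last line of (\ref{step}) is at most
\[
Ch_n2^{-n}\big(2^{(1+5\kappa)k-n}+2^{-\beta_4k}\big)Q\le C2^{-(9/16-6\kappa)n}Q .
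\]
By (\ref{leib}), $[\tilde\sigma_n(0)]\le C2^{-(1/16-7\kappa)n}Q$, which implies the lemma.
\end{proof}

We can now estimate the stress.

\begin{prop}\label{prop:stress}
If $J$ is larger than a suitable constant, then $\Xi\le M$, and there are
deterministic matrices $\mathsf c_n(t)$ such that
\[
\Delta_j(\sigma_n-\mathsf c_n)=O(G_{j,n};2^{-n/40}M),\qquad
J-1\le n\le2N+1,\quad0\le j\le n+2 .
\]
\end{prop}

\begin{proof}
For $n-2\le m\le n$ let $\zeta_m$ be equal to $\overline E(Z_m(0)|\cG_{r_0})$ when the
modulus of this variable is at most $h_n$, and to zero otherwise. Lemma \ref{lem:OU}
gives $\|Z_m(0)-\zeta_m\|_2\le C2^{-n}$. By (\ref{first}),
$\tilde a_m(0)-\zeta_m=O(2^{5\kappa n};2^{-n}Q)$.

Let $F_0$ be obtained from $\tilde\sigma_n(0)$ by replacing each $\tilde a_m(0)$ by
$\zeta_m$. Then $F_0$ is $\cG_{r_0}$-measurable, $|F_0|\le C2^{(1+2\kappa)n}$, and
\[
\tilde\sigma_n(0)-F_0=F'+F'',\qquad|F'|\le C2^{(1/2+6\kappa)n},\qquad
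\|F''\|_2\le Ch_n2^{-n}Q .
\]
Put $F_1=\overline E(F'|\cG_r)$. Since $[F_0]=0$, Lemma \ref{lem:local} gives
\[
\|\sigma_n-F_0^\flat-F_1^\flat\|_2\le[F']+\|F''\|_2
\le[\tilde\sigma_n(0)]+2\|F''\|_2\le C2^{-n/20}Q .
\]

We apply Lemma \ref{lem:av} to $F_0$ with $\ell=r_0$ and to $F_1$ with $\ell=r$. The
quantity $\|F\|_\infty(2^j\ell)^{5/4}$ is at most $C2^{5j/4}2^{(-1/4+4\kappa)n}$ in the
first case and $C2^{5j/4}2^{(-9/32+6\kappa)n}$ in the second. In both cases
\[
\|F\|_\infty\ell^2\le C2^{(-3/4+6\kappa)n},\qquad
\|F\|_\infty\ell^22^jh_k\le C2^j2^{(-9/32+7\kappa)n}.
\]
Hence, with $\mathsf c_n=\overline E(F_0+F_1|t)$,
\[
\Delta_j(\sigma_n-\mathsf c_n)=Y_1+Y_2,\qquad
\|Y_1\|_p\le C_p2^{-\kappa n}G_{j,n},\qquad\|Y_2\|_2\le C2^{-n/20}Q ,
\]
for all $2\le p<\infty$. As $G_{j,n}\le C4^n$, a large fixed $p$ gives
\[
\|(|Y_1|-G_{j,n})_+\|_2^2\le G_{j,n}^{2-p}\|Y_1\|_p^p\le C4^{-n}.
\]
We conclude that
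$\|(|\Delta_j(\sigma_n-\mathsf c_n)|-G_{j,n})_+\|_2\le C2^{-n/20}Q$. For $j\ge1$ the
constant $\mathsf c_n$ plays no role. Taking the maximum over $j$ and $n$ we get
$\Xi\le C2^{-J/40}(M+\Xi)$. So $\Xi\le M$ for large $J$, and the proposition follows.
\end{proof}

\section{Construction of the homogeneous and stationary solutions}\label{sec:main}

We first combine Propositions \ref{prop:split} and \ref{prop:stress}. The integer $J$
is fixed in the following proof. For $N<J$ we put $a=0$ and $v=u$.

\begin{thm}\label{thm:energy}
There are constants $J$ and $C$, depending only on $\chi$ and $\theta$, with the
following property. For all $L\ge1$, $N\ge0$, $R\ge4^{N+1}$, $\gamma\ge0$ and $T>0$, the
solution $u=a+v$ of (\ref{gal}) satisfies $|\Delta_ja|\le Cj2^{j/2}$ for all $j\ge0$, and
\[
E\|v(T)\|_{L^2}^2+\int_0^TE\big(\|\nabla v\|_{L^2}^2+\gamma\|v\|_{L^2}^2\big)dt
\le C\big(E\|u(0)\|_{L^2}^2+T\big).
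\]
\end{thm}

\begin{proof}
For $N<J$ this is (\ref{basic}). Let $N\ge J$, and put
\[
\mathcal D=\sum_{j=J}^{2N}4^jg_j\|v_j\|_1,\qquad
\mathcal N=\frac1T\int_0^TE|\langle a\otimes a,\nabla v\rangle|dt .
\]
We apply It\^o's formula to $\cE(u)$. The stochastic integral is a martingale, because
$\|v\|_{L^2}\le\|u\|_{L^2}$. Proposition \ref{prop:split} gives
\begin{equation}\label{ito}
\begin{split}
&\frac1{2T}E\|v(T)\|_{L^2}^2+\gamma\|v\|_2^2+\frac12\|\nabla v\|_2^2+c\mathcal D\\
&\qquad\le\frac1{2T}E\|u(0)\|_{L^2}^2+C8^J+CJ2^{-J/2}M^2+\mathcal N .
\end{split}
\end{equation}

Let $\mathsf c=\sum_n\mathsf c_n$. Since $\nabla v$ has mean zero,
\[
\mathcal N\le\sum_{j\ge0}\mathcal N_j,\qquad
\mathcal N_j=\big\|\,|\nabla v_j|\,|\widetilde\Delta_j(a\otimes a-\mathsf c)|\,\big\|_1 .
\]
By (\ref{bony}), the bound $|\pi_l(a)|\le Ch_l^2$ and Proposition \ref{prop:stress},
\[
\widetilde\Delta_j(a\otimes a-\mathsf c)=O\big(2^{(1+5\kappa)j};2^{-(j\vee J)/40}M\big).
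\]
We pair the bounded part with $\|\nabla v_j\|_1$. This norm is at most $M$ for $j<J$,
and at most $C2^j\|v_j\|_1$ for $J\le j\le N$. We pair the other part with
$\|\nabla v_j\|_2\le M$. Since $4^jg_j\ge2^{5j/2}$ for $j\le N$, we obtain
\[
\sum_{j\le N}\mathcal N_j\le C4^JM+C2^{-J/4}\mathcal D+CJ2^{-J/40}M^2 .
\]
For $j>N$ no cancellation is needed. Indeed, $\widetilde\Delta_j$ annihilates
$\mathsf c$ and $S_{j-5}a\otimes S_{j-5}a$, so that
\[
|\widetilde\Delta_j(a\otimes a-\mathsf c)|
\le C\sum_l\|a_l\|_{L^\infty}\sum_{l\ge j-4}\|a_l\|_{L^\infty}\le CN^22^{N/2}g_j .
\]
Hence $\sum_{N<j\le2N}\mathcal N_j\le CN^22^{-N/2}\mathcal D\le C2^{-J/4}\mathcal D$ and
$\sum_{j>2N}\mathcal N_j\le CN^22^{-N}M$.

Recall that $M^2\le3(1+\|\nabla v\|_2^2+T^{-1}E\|u(0)\|_{L^2}^2)<\infty$. We fix $J$ so
large that Proposition \ref{prop:stress} holds, and that the multiples of $\mathcal D$
and $\|\nabla v\|_2^2$ on the right of (\ref{ito}) are at most half of those on the
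left. Young's inequality for the term $C4^JM$ completes the proof.
\end{proof}

In particular $M^2\le C(1+T^{-1}E\|u(0)\|_{L^2}^2)$. From now on $N\ge J$. The next
lemma lets us pass to the limit in the nonlinear term.

\begin{lem}\label{lem:tail}
For $j\ge0$,
\begin{align}
\|D_j(u\otimes u-S_nu\otimes S_nu)\|_1&\le C8^j2^{-n/40}M^2,&& n\ge j+2,\label{tail}\\
\|D_j(u\otimes u)\|_1+\|D_j(S_nu\otimes S_nu)\|_1&\le C8^j(M^2+\|v\|_2^2),&& n\ge0 .
\label{size}
\end{align}
\end{lem}

\begin{proof}
By (\ref{bony}), the field in (\ref{tail}) equals $\sum_{l>n}D_j\sigma_l(u)$. For
$l\ge3$ we have $\|\sigma_l(u)-\sigma_l(a)\|_1\le Ch_l2^{-l}M^2$. Lemma
\ref{lem:kernel}(ii) and Proposition \ref{prop:stress} give
$\|D_j\sigma_l(a)\|_1\le C2^j(G_{j,l}+2^{-l/40}M)$. Summing over $l$ proves
(\ref{tail}). For $n\le j+2$ we have
$\|D_j(S_nu\otimes S_nu)\|_1\le C2^j(h_j^2+\|v\|_2^2)$. Together with (\ref{tail}),
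this gives (\ref{size}).
\end{proof}

We turn to the whole space. We call $B$ a \emph{solenoidal Wiener process} if it is
an $(\cF_t)$-Wiener process with values in $\mathcal S'(\R^3;\R^3)$ and
$E(B(t),\phi)^2=t(\LP\phi,\phi)$. Thus $\partial_tB$ is the Leray projection of
space-time white noise.

\begin{defi}\label{def:sol}
A solution of (\ref{NS}) consists of a filtered probability space, a solenoidal Wiener
process $B$, and an adapted divergence-free process $(u(t))_{t\ge0}$ with continuous
paths in $\mathcal S'(\R^3;\R^3)$, such that for all $T>0$ and
$\phi\in\mathcal S(\R^3;\R^3)$:
\begin{enumerate}
\item $S_nu\in L^2(\Omega\times[0,T];L^2_w)$ for all $n$, and
$(S_nu\otimes S_nu,\nabla\LP\phi)$ converges in $L^1(\Omega\times[0,T])$ as
$n\to\infty$;
\item almost surely, for all $t\le T$,
\[
(u(t)-u(0)-B(t),\phi)=\int_0^t\Big\{(u,\triangle\phi-\gamma\phi)
+\lim_{n\to\infty}(S_nu\otimes S_nu,\nabla\LP\phi)\Big\}d\tau .
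\]
\end{enumerate}
The solution is homogeneous if the law of $u$ is invariant under translations of
$\R^3$, and stationary if it is invariant under shifts of time.
\end{defi}

The test functions need not be divergence free, so the pressure gradient is determined
by the velocity. The following theorem is our main result.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item Let $\gamma\ge0$. Let $\mathfrak m$ be a translation invariant probability
measure on the divergence-free fields in $L^2_{\rm loc}(\R^3;\R^3)$, with
\[
\mathfrak e=\int\!\!\int_{[0,1]^3}|f|^2dx\,\mathfrak m(df)<\infty .
\]
Then (\ref{NS}) has a homogeneous solution with initial law $\mathfrak m$. It can be
written as $u=a+v$, where $|\Delta_ja|\le Cj2^{j/2}$ for all $j$ and, for almost all
$(t,x)$,
\[
E|v(t,x)|^2+\int_0^tE\big(|\nabla v|^2+\gamma|v|^2\big)(\tau,x)d\tau
\le C(\mathfrak e+t).
\]
\item Let $\gamma>0$. Then (\ref{NS}) has a homogeneous stationary solution. It can be
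written as $u=a+v$, where $|\Delta_ja|\le Cj2^{j/2}$ for all $j$ and, for almost all
$(t,x)$,
\[
E|\nabla v(t,x)|^2+\gamma E|v(t,x)|^2\le C .
\]
\end{enumerate}
The constant $C$ does not depend on $\gamma$ or $\mathfrak m$. For any $L_N\to\infty$
and $R_N\ge4^{N+1}$, such solutions are obtained as limits in law, along a subsequence
of $N\to\infty$, of solutions of (\ref{gal}). The convergence is that of all blocks
$\Delta_ju$ jointly, in $L^2_{\rm loc}([0,\infty);L^2_w)$.
\end{thm}

\begin{proof}
We first choose the approximations $u^N$. In case (i) we take the initial data given by
Proposition \ref{prop:per}, independent of $W$. In case (ii), the Krylov--Bogoliubov
argument for (\ref{gal}) started at zero, together with (\ref{basic}), gives a
translation invariant stationary law with finite second moment. We start $u^N$ from
this law.

In both cases $(u^N,a^N,v^N)$ is homogeneous. Hence expected norms per unit volume
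control expected norms with any integrable weight. In case (ii) the norms
$\|v^N\|_2$ and $\|\nabla v^N\|_2$, and the left-hand sides in Lemma \ref{lem:tail},
do not depend on $T$. We may therefore let $T\to\infty$ in Theorem \ref{thm:energy} and
Lemma \ref{lem:tail}, which removes the initial energy. So in both cases $a^N$ and $v^N$
satisfy the bounds stated in the theorem, and the factors $M^2$ and $M^2+\|v\|_2^2$ in
Lemma \ref{lem:tail} can be replaced by a constant $C_*$. Here and below $C_*$ may
depend on $T$, $\gamma$ and $\mathfrak e$, but not on $N$, $j$ or $n$.

Let $B^N=\LP\theta_NW$. For $j\le2N+1$,
\begin{equation}\label{block}
u^N_j(t)=u^N_j(0)+B^N_j(t)
+\int_0^t\big\{(\triangle-\gamma)u_j^N-D_j(u^N\otimes u^N)\big\}d\tau .
\end{equation}
Fix $j$, and let $\mathcal V$ be the space of Proposition \ref{prop:comp}. The variables
$u_j^N(0)$ are bounded in $L^2(\Omega;\mathcal V)$. The Wiener processes $B^N_j$ are
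bounded in probability in $C^{1/4}([0,T];\mathcal V)$. The differences $u_j^N-B_j^N$ are
bounded in probability in $L^2(0,T;\mathcal V)$, and by (\ref{size}) and (\ref{block})
so are their time derivatives in $L^1(0,T;L^1_w)$. By Proposition \ref{prop:comp}, the
triples $(u_j^N(0),u_j^N,B_j^N)$ are tight in
\[
L^2_w\times L^2_{\rm loc}([0,\infty);L^2_w)\times C([0,\infty);L^2_w).
\]

By the theorems of Prokhorov and Skorokhod on the countable product of these spaces, we
may assume that all the triples converge almost surely along a subsequence. On $[0,T]$
the limits have second moments at most $C_*8^j$. The relations
$f_j=\Delta_j(f_{j-1}+f_j+f_{j+1})$ pass to the limit. Hence the limits are the blocks
of divergence-free tempered distributions $u^{\rm in}$, $u$ and $B$.

The map $f\mapsto D_j(f\otimes f)$ is continuous from $L^2(0,T;L^2_w)$ to
$L^1(0,T;L^1_w)$. By Fatou's lemma and Lemma \ref{lem:tail}, the sequence
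$(D_j(S_nu\otimes S_nu))_n$ is Cauchy in $L^1(\Omega\times[0,T];L^1_w)$ and bounded there
by $C_*8^j$. Let $\Phi_j$ be its limit. If we replace $u^N\otimes u^N$ by
$S_nu^N\otimes S_nu^N$ in (\ref{block}), the error in the same space is at most
$C_*8^j2^{-n/40}$. Letting first $N\to\infty$, by Fatou's lemma, and then $n\to\infty$,
we get for almost all $t$
\begin{equation}\label{limit}
u_j(t)=u^{\rm in}_j+B_j(t)+\int_0^t\{(\triangle-\gamma)u_j-\Phi_j\}d\tau .
\end{equation}

The right-hand side of (\ref{limit}) is continuous in $L^1_w$, and the supremum of its
norm over $[0,T]$ has expectation at most $C_*8^j$. For $\phi\in\mathcal S$ we have
$|\widetilde\Delta_j\phi|\le C_\phi16^{-j}w$, where $C_\phi$ is a Schwartz seminorm. We
pair (\ref{limit}) with $\widetilde\Delta_j\phi$ and sum over $j$. This shows that $u$
has a version which is continuous in $\mathcal S'$, with $u(0)=u^{\rm in}$. By dominated
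convergence in $j$, this version satisfies (i) and (ii) of Definition \ref{def:sol}.

The covariance of $B^N$ is a Riemann sum converging to that of a solenoidal Wiener
process. The increments of $B^N$ after time $t$ are independent of $u^N(0)$ and of the
restrictions of $u^N$ and $B^N$ to $[0,t]$, taken jointly, and this independence passes
to the limit. So $B$ is a solenoidal Wiener process for the filtration generated by
$(u,B)$. Invariance of the law under translations, and in case (ii) under time shifts,
also passes to the limit. In case (i), $u(0)$ has law $\mathfrak m$ by Proposition
\ref{prop:per}.

Finally, $v^N$ is a function of $u^N$ and is bounded in
$L^2(\Omega\times[0,T];\mathcal V)$ for each $T$. Let $v$ be a weak limit along a further
subsequence, and $a=u-v$. Then $a^N_j$ converges weakly to $a_j$ in
$L^2(\Omega\times[0,T];L^2_w)$. The bounds stated for $a$ and $v$ define closed convex
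sets, so they hold in the limit.
\end{proof}

\begin{rem}
Equation (\ref{gal}) contains no counterterm and does not involve $\chi$. Lemma
\ref{lem:tail} holds for every admissible $\chi$. The proof above therefore shows that the
same process $u$ satisfies Definition \ref{def:sol} for every such $\chi$. In particular
its nonlinear term does not depend on this choice.
\end{rem}

\begin{rem}
As in Leray's theory, we make no claim of uniqueness, and the limit may depend on the
subsequence. In (ii) the bound on $E|\nabla v|^2$ is uniform as $\gamma\downarrow0$, but
the bound on $E|v|^2$ is not. We do not know whether a homogeneous stationary solution in
the sense of Definition \ref{def:sol} exists for $\gamma=0$.
\end{rem}

We close by showing that at high frequencies the stationary solutions have the energy
spectrum of the linear equation. Let $\varphi_j$ be the symbol of $\Delta_j$.

\begin{cor}
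The solutions constructed in Theorem \ref{thm:main}(ii) satisfy, for $j\ge1$ and with $C$
independent of $\gamma$,
\[
\Big|\big(E|\Delta_ju(t,x)|^2\big)^{1/2}
-\Big(\int_{\R^3}\frac{\varphi_j(\xi)^2}{|\xi|^2+\gamma}\frac{d\xi}{(2\pi)^3}\Big)^{1/2}\Big|
\le C2^{j/2000}.
\]
In particular their mean energy is infinite, and the power $2^{j/2}$ in Theorem
\ref{thm:main}(ii) cannot be lowered.
\end{cor}

\begin{proof}
For $1\le j<J$ both terms are bounded by $C$. For $j\ge J$ we apply (\ref{first}) to the
stationary approximations, with $m=n=j$ and $z=0$. For large $T$ we have $Q\le2M\le C$,
so $\|u_j^N\|_2$ and $\|Z_j(0)\|_2$ differ by at most $C2^{5\kappa j}$. As $T\to\infty$
and then $N\to\infty$, $\|Z_j(0)\|_2^2$ tends to the integral in the statement. Both for
$u^N$ and for $u$, truncating $|u_j|$ at the level $Cj2^{j/2}$ changes its $L^2$-norm by
at most $C2^{-j}$. The truncated norms converge by dominated convergence.
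\end{proof}

\appendix
\section{Appendix}

\subsection{Periodic approximation of homogeneous fields}

Approximations of the following kind go back to \cite{VF}.

\begin{prop}\label{prop:per}
Let $f$ have the law $\mathfrak m$ of Theorem \ref{thm:main}(i), and let
$L_N,R_N\to\infty$. On an extension of the probability space there are homogeneous fields
$f^N\in\cH_{L_N,R_N}$ with $E\|f^N\|_{L^2}^2\le\mathfrak e$ and
$E\|f^N-f\|_{L^2_w}^2\to0$.
\end{prop}

\begin{proof}
We take a mean square continuous version of $f$. By the mean ergodic theorem,
$\chi(2^nD)f$ converges in mean square to a random constant $\bar f$, which is invariant
under translations. Put $f'=f-\bar f$. Let $U$ be uniform on $[0,1)^3$ and independent of
$f$. Let $F^N$ be the periodic extension of the restriction of $f'$ to the cube
$L_N(U-[0,1)^3)$.

The pair $(\bar f,F^N)$ is homogeneous, and $E|\bar f+F^N(x)|^2=\mathfrak e$. Given $U$,
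the second moment of $F^N(x)$ equals that of $f'(x)$. Each $x$ lies in the cube with
probability tending to one. Hence $E|F^N(x)-f'(x)|^2$ is bounded and tends to zero for
every $x$.

We set $f^N=\bar f+\Pi F^N$. It remains to show that $(1-\Pi)F^N\to0$ in mean square. Let
$T_n=\chi(2^{-n}D)-\chi(2^nD)$. The operator $\LP T_n$ has a Schwartz kernel, and
$\LP T_nF^N\in\cH$ for large $N$. Therefore
\begin{align*}
\limsup_{N\to\infty}E\|(1-\Pi)F^N\|_{L^2}^2
&\le\lim_{N\to\infty}E\|F^N-\LP T_nF^N\|_{L^2}^2\\
&=E|f'(0)-T_nf'(0)|^2 ,
\end{align*}
where we used $\dv f'=0$. The right-hand side tends to zero as $n\to\infty$.
\end{proof}

\subsection{Compactness in weighted spaces}

\begin{prop}\label{prop:comp}
Let $\mathcal V$ be the Hilbert space with squared norm
$\int_{\R^3}(|f|^2+|\nabla f|^2)(1+|x|)^{-7/2}dx$. The embedding of $\mathcal V$ in $L^2_w$
is compact. A bounded subset of $L^2(0,T;\mathcal V)$ whose time derivatives are bounded in
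$L^1(0,T;L^1_w)$ is relatively compact in $L^2(0,T;L^2_w)$.
\end{prop}

\begin{proof}
The first assertion follows from Rellich's theorem, since $w(x)(1+|x|)^{7/2}\to0$ at
infinity. The second is Corollary 4 of \cite{Si}, applied to
$\mathcal V\subset L^2_w\subset L^1_w$. That corollary states the following. If
$X\subset B\subset Y$ are Banach spaces, the first embedding is compact and
$1\le p<\infty$, then a set bounded in $L^p(0,T;X)$ with derivatives bounded in
$L^1(0,T;Y)$ is relatively compact in $L^p(0,T;B)$.
\end{proof}

\end{document}
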